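\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\bf An Obstruction to Smoothing Convex Functions on Three-Manifolds of Nonnegative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convex exhaustion functions are a basic tool in the study of complete noncompact manifolds of nonnegative sectional curvature. Cheeger and Gromoll showed that a continuous one always exists, and Greene and Wu showed that a smooth one exists when the curvature is positive. In this work we show that the second result does not extend to nonnegative curvature, already in dimension three. We construct a complete smooth metric of nonnegative sectional curvature on $\R^3$ for which every convex function of class $C^{2,\alpha}$, $\alpha>0$, is constant. This manifold also has no exhaustion by compact convex domains with smooth boundary, and its convex exhaustion functions cannot be smoothed even on compact sets. Surfaces of nonnegative curvature do have smooth convex exhaustions, so three is the lowest dimension in which the obstruction occurs.
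\end{abstract}

\noindent{\it Keywords:} Convex functions, nonnegative sectional curvature, smooth approximation

\section{Introduction}

A function on a Riemannian manifold is convex if it is convex along every geodesic. Such functions control the structure of complete noncompact manifolds of nonnegative sectional curvature. Every such manifold has a convex exhaustion, built from Busemann functions, and the soul theorem comes from studying its sublevel sets \cite{GM,CG}.

This exhaustion is in general only Lipschitz. In Euclidean space one would mollify it, but on a curved manifold mollification introduces small errors in the Hessian. Greene and Wu \cite{GW76,GW79} showed that these errors can be absorbed when the function is strictly convex. They deduced that positive curvature gives a $C^\infty$ convex exhaustion. Their work leaves two questions open.
\begin{enumerate}
\item Does every complete noncompact manifold of nonnegative sectional curvature have a $C^\infty$ convex exhaustion?
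\item Can a convex function that is not strictly convex be approximated, on compact sets, by $C^\infty$ convex functions?
\end{enumerate}

In this work we answer both questions negatively with a metric on $\R^3$ (Theorem~\ref{thm:main}). We also show that the first question has a positive answer for surfaces, which determines exactly the dimensions in which it does (Theorem~\ref{thm:dim}).

The example is a perturbation of a capped round cylinder. On most of each cross-section, closed geodesics force a convex function $f$ to equal a function $\Phi(t)$ of the height alone. Over a small patch of the cross-section we then arrange three curves that are geodesics up to a negligible error. The first passes through the center of the patch and bounds $f$ there from above. The second runs into the center from the left, and keeps $f$ almost constant along its length. The third comes from the right with a small tilt, and forces $f$ to rise by about $\eps h^2\Phi'/2$ within distance $h$ of the center. Thus a second derivative of $f$ changes by a multiple of $\eps\Phi'$ over a distance of order $h$. The perturbation remains small in any prescribed $C^k$ norm as $h\to0$. We can therefore place infinitely many patches side by side, with $h$ much smaller than $\eps$, and a smooth convex function must then have $\Phi'\le0$.

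\section{Convex Functions and Curvature: Notation and Fundamentals}

Manifolds are connected and metrics are $C^\infty$. We write $\sec$ for sectional curvature. Regularity classes such as $C^{2,\alpha}$ are meant locally.

\begin{definition}[Convexity and exhaustion]
A continuous function on an open subset of a Riemannian manifold is convex if its restriction to every geodesic segment in that subset is convex. It is strictly convex if it is locally the sum of a convex function and a smooth function with positive definite Hessian. A function on the whole manifold is an exhaustion if its sublevel sets are compact.
\end{definition}

\begin{definition}[Smooth convex domain]
A smooth convex domain is a compact, connected, locally geodesically convex set that is a smooth submanifold with boundary, of full dimension.
\end{definition}

A convex function is constant on each closed geodesic. We also use two results of Cheeger and Gromoll \cite{CG}, for a complete noncompact manifold with $\sec\ge0$.
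\begin{itemize}
\item[(CG1)] There is a convex exhaustion.
\item[(CG2)] If $D$ is a smooth convex domain, then $-\dist(\cdot,\partial D)$ is convex in the interior of $D$ \cite[Theorem 1.10]{CG}.
\end{itemize}

Our metrics are diagonal in suitable coordinates:
\begin{equation}\label{eq:diag}
g=dt^2+a^2dx^2+b^2dy^2,
\end{equation}
where $a,b$ are positive functions of $(x,y,t)$. Subscripts $x,y,t$ on functions denote partial derivatives. Set
\begin{gather}
k=-\frac{(a_y/b)_y+(b_x/a)_x+a_tb_t}{ab},\qquad k_1=-\frac{a_{tt}}a,\qquad k_2=-\frac{b_{tt}}b,\label{eq:k}\\
c_1=\frac{a_{ty}-a_yb_t/b}{ab},\qquad c_2=\frac{b_{tx}-b_xa_t/a}{ab}.\label{eq:c}
\end{gather}

\begin{lemma}[Curvature criterion]\label{lem:crit}
If $k\ge\frac12$, $c_1^2\le k_1/4$ and $c_2^2\le k_2/4$, then the metric \eqref{eq:diag} has $\sec\ge0$.
\end{lemma}

The proof and the Christoffel symbols of \eqref{eq:diag} are given in Appendix~\ref{app:diag}.

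\subsection{Prior Work on Smoothing Convex Functions}

The closest earlier work is that of Greene and Wu \cite{GW76,GW79}; see \cite{Greene} for its history. They proved that a strictly convex function on any Riemannian manifold can be uniformly approximated by smooth strictly convex functions. For a function that is only convex, their method gives smooth approximations whose Hessians may have small negative eigenvalues. Approximately convex functions of this kind remain the working substitute in nonnegative curvature; a recent three-dimensional example is \cite{Hu}.

Azagra and Ferrera \cite{AF} record the approximation of general convex functions as an open problem. For complete manifolds with $\sec\le0$, they obtain $C^1$ convex approximations on bounded convex sets by infimal convolution with the squared distance. Azagra \cite{Az} obtains uniform approximation by analytic convex functions on $\R^n$, and by $C^1$ convex functions on Cartan--Hadamard manifolds.

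On the negative side, Smith \cite{Smith} gave convex functions on flat manifolds that cannot be globally approximated by smoother convex functions (see the account in \cite{Az}). Such examples do not decide the first question above, because on a complete flat manifold the squared distance to a soul is a smooth convex exhaustion. In our example there is no nonconstant smooth convex function at all.

We borrow two known devices. Passing to a convex graph to modify the end of a nonnegatively curved manifold is used by Guijarro \cite{Gu}. The inequality $|dU|^2\le C\|U\|_{C^2}U$, for a nonnegative compactly supported function $U$, is Glaeser's \cite{Gl}.

\section{Construction of the Metric}

We can now state the main result.

\begin{theorem}[No smooth convex functions]\label{thm:main}
There is a complete $C^\infty$ metric $g$ on $\R^3$, with $\sec\ge0$, that has the following properties.
\begin{enumerate}
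\item Every convex function on $(\R^3,g)$ of class $C^{2,\alpha}$, for some $\alpha\in(0,1]$, is constant.
\item There is a compact set that is not contained in any smooth convex domain.
\item For every convex exhaustion $F$, there is a compact set on which $F$ is not a uniform limit of $C^{2,\alpha}$ convex functions, even if these are only required to be defined near that set.
\end{enumerate}
\end{theorem}

This section constructs $g$, and Section~\ref{sec:ver} verifies the three properties.

Let $\Sigma$ be the unit two-sphere, with metric $g_\Sigma$. Put $\phi(t)=10^{-5}e^{8/t}$ for $-2\le t<0$ and $\phi(t)=0$ for $t\ge0$. For $t<0$ we have $\phi'=-8t^{-2}\phi$ and $\phi''=16t^{-4}(4+t)\phi>0$. Hence, on $[-2,\infty)$,
\begin{equation}\label{eq:phi}
0\le\phi\le10^{-5},\qquad |\phi'|\le10^{-5},\qquad \phi'^2\le10^{-4}\phi''.
\end{equation}
Let $\rho=1-\phi$ on $[-2,\infty)$. Extend $\rho$ smoothly to an interval $[-t_0,\infty)$, so that $\rho''<0$ on $(-t_0,0)$ and $\rho(t)=\sin(t+t_0)$ near $-t_0$. Then
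\[
g_0=dt^2+\rho(t)^2g_\Sigma
\]
is a complete metric on $\R^3$, in polar coordinates with radius $t+t_0$. It has $\sec>0$ for $t<0$, and it is the product $dt^2+g_\Sigma$ for $t\ge0$.

\subsection{A Single Block via Diagonal Metrics}\label{sec:block}

Fix an integer $T\ge3$ and a number $0<r<1/100$. Use longitude $x$ and latitude $y$ on $\Sigma$, so that $g_\Sigma=\cos^2y\,dx^2+dy^2$, and let
\[
Q=\{|x|,|y|<4r\},\qquad Q'=\{|x|,|y|\le3r\}.
\]
Choose smooth cutoff functions with values in $[0,1]$ as follows.
\begin{itemize}
\item $\zeta(x,y)$ has compact support in $Q$, is even in $y$, and equals $1$ near $Q'$.
\item $m(y)$ is even, has compact support in $(-2r,2r)$, and satisfies $m(0)=1$.
\item $\kappa(x)$ equals $1$ for $x\le r$ and $0$ for $x\ge2r$.
\end{itemize}
Fix also a smooth convex function $\eta_0$ with $\eta_0(s)=0$ for $s\le0$ and $\eta_0(s)=s-\frac12$ for $s\ge1$.

The block has four parameters $\delta,N,\eps,h$, which satisfy
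\[
0<\eps<\delta<1,\qquad N\ge1,\qquad N\eps\le1,\qquad 0<h<r.
\]
We put $\lambda=\eps h$ and $\sigma=N\lambda^2$, so that $\lambda^2\le\sigma\le\lambda\le\delta$. \emph{The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $r$, $T$ and the fixed functions above. They do not depend on the four parameters.}

\begin{definition}[Admissible parameters]
The parameters are admissible if $\delta$, $1/N$ and $\eps/\delta$ lie below positive thresholds that depend only on $r$, $T$ and the fixed functions. The thresholds are determined by the finitely many smallness requirements in the proofs below. There is no further condition on $h$.
\end{definition}

Define
\[
\ell(x)=\kappa(x)\bigl(hx-\tfrac12h^2\bigr),\qquad w=-\ell''.
\]
Then $w$ is supported in $[r,2r]$, and each of its derivatives is $O(h)$. Set
\[
U=\zeta\,(\delta y^2+\sigma),\qquad V=\zeta\,(\delta x^2+\sigma),\qquad W=\eps\,w(x)m(y),
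\]
and, on $Q\times[-2,T+2]$,
\begin{equation}\label{eq:ab}
a=\rho\cos y-e^{-t}U+tW,\qquad b=\rho-e^{-t}V.
\end{equation}
The term $W$ produces the tilt described in the introduction. The terms containing $\delta$ and $\sigma$ supply the curvature and convexity needed to accommodate it.

Let $g'$ be the metric \eqref{eq:diag} with these coefficients, extended by $g_0$ to $\Sigma\times[-2,T+2]$. Fix a smooth function $\nu(t)$ that vanishes near $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. On $\{t\le T+2\}\subset\R^3$, put
\[
\hat g=g_0+\nu(t)(g'-g_0).
\]
By construction,
\begin{equation}\label{eq:small}
\|\hat g-g_0\|_{C^T(\{t\le T+2\})}\le C\delta.
\end{equation}

\begin{lemma}[Curvature of a block]\label{lem:curv}
For admissible parameters, $\hat g$ has $\sec\ge0$.
\end{lemma}

To continue the block beyond height $T$, we need a convex function near its top. Define
\[
\eta(x)=\kappa(x)\,h^2\eta_0(x/h),\qquad \psi(x,y)=\eps\,m(y)\eta(x),\qquad u=t+\psi,
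\]
where $\psi$ is extended by zero to $\Sigma$. Then $\eta=\ell$ for $x\ge h$, and $0\le\psi\le C\lambda\le1$. The function $u$ is smooth, but its second derivative in $x$ varies by an amount of order $\eps$ on the interval $[0,h]$.

\begin{lemma}[Convexity at the top of a block]\label{lem:hess}
For admissible parameters, $\Hess_{\hat g}u+du^2\ge0$ on $\Sigma\times[T,T+2]$.
\end{lemma}

Lemmas~\ref{lem:curv} and~\ref{lem:hess} are proved in Appendices~\ref{app:curv} and~\ref{app:hess}.

\subsection{Completing a Block via a Convex Graph}

\begin{proposition}[Complete block]\label{prop:block}
For admissible parameters, there is a metric $\tilde g$ on $\R^3$ such that
\begin{enumerate}
\item $\tilde g$ has $\sec\ge0$;
\item $\tilde g=\hat g$ on $\{t\le T\}$;
\item $\tilde g=g_0$ outside $\supp\zeta\times[-2,\infty)$;
\item $|\tilde g-g_0|_{g_0}\le C\delta$ everywhere.
\end{enumerate}
\end{proposition}

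\begin{proof}
Choose a smooth function $\mu$ on $(-\infty,T+\frac32)$ that vanishes on $(-\infty,T+1]$, satisfies $\mu''\ge\mu'\ge0$, and tends to infinity at $T+\frac32$. A suitable convex nondecreasing function of $e^s$ has these properties.

Let $D=\{u<T+\frac32\}$, with the origin included. Then $D\subset\{t<T+2\}$. Where $u\ge T+1$ we have $t\ge T$, so Lemma~\ref{lem:hess} gives
\[
\Hess_{\hat g}(\mu\circ u)=\mu'\Hess_{\hat g}u+\mu''du^2\ge\mu'\bigl(\Hess_{\hat g}u+du^2\bigr)\ge0.
\]
Elsewhere $\mu\circ u=0$. The graph of $\mu\circ u$ in $(D,\hat g)\times\R$ therefore has semidefinite second fundamental form. By Lemma~\ref{lem:curv} and the Gauss equation, its induced metric $\hat g+\mu'(u)^2du^2$ has $\sec\ge0$.

Let $\chi:\R\to(-\infty,T+\frac32)$ be the inverse of the function
\[
s\mapsto T+1+\int_{T+1}^s\sqrt{1+\mu'^2}.
\]
Then $\chi(s)=s$ for $s\le T+1$, and $\chi'^2\,(1+\mu'(\chi)^2)=1$. The map
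\[
\Theta(q,t)=\bigl(q,\ \chi(t+\psi(q))-\psi(q)\bigr),\qquad q\in\Sigma,
\]
is a diffeomorphism from $\R^3$ onto $D$. It is the identity on $\{t\le T\}$ and satisfies $u\circ\Theta=\chi\circ u$. Define
\[
\tilde g=\Theta^*\bigl(\hat g+\mu'(u)^2du^2\bigr)=\Theta^*\hat g+\bigl(1-\chi'(u)^2\bigr)du^2.
\]
Properties 1 and 2 follow. On $\{t\ge T\}$ we have
\[
\Theta^*dt=\chi'(u)\,dt+(\chi'(u)-1)\,d\psi,\qquad 0<\chi'\le1,\qquad |d\psi|\le C\lambda.
\]
Together with \eqref{eq:small}, this gives
\[
\tilde g=\chi'^2dt^2+(1-\chi'^2)dt^2+g_\Sigma+O(\delta)=g_0+O(\delta).
\]
Outside $\supp\zeta$ the error vanishes, since there $\psi=0$ and $\hat g=g_0$. This proves properties 3 and 4.
\end{proof}

Above height $T$, the higher derivatives of $\tilde g$ may be large when $h$ is small. This will cause no difficulty, because we let $T\to\infty$ along the sequence of blocks.

\subsection{Assembling the Blocks}\label{sec:assemble}

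Fix a point $p_\infty\in\Sigma$ and an oriented great circle $\Lambda$ through it. For $j\ge1$, let $p_j\in\Lambda$ be the point at signed distance $2^{-j}/100$ from $p_\infty$. For $1\le j\le\infty$, let $\Gamma_j^+$ and $\Gamma_j^-$ be the great circles through $p_j$ that make angles $\pm\pi/4$ with $\Lambda$. They are orthogonal, they meet $\Lambda$ only at $\pm p_j$, and $\Gamma_j^\pm\to\Gamma_\infty^\pm$ as $j\to\infty$.

For finite $j$, the union of the circles $\Gamma_i^\pm$ with $i\ne j$, including $i=\infty$, is a compact set that does not contain $p_j$. Choose a closed disc $D_j$ about $p_j$, of radius at most $2^{-j}/1000$, that misses this set. These discs are pairwise disjoint.

For block $j$, take $T_j=j+2$ and use coordinates centered at $p_j$, with $\Gamma_j^+$ as the equator $y=0$ and $\Gamma_j^-$ containing the meridian $x=0$. Choose $r_j$ so small that $\overline Q\subset D_j$. Let $C_j$ bound all the constants $C$ for this block, including the one in \eqref{eq:key} below. Choose admissible parameters in the order $\delta_j,N_j,\eps_j,h_j$, subject to
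\begin{equation}\label{eq:choice}
C_j\delta_j\le2^{-j-1},\qquad \eps_j\le\frac1j,\qquad C_jN_j\eps_j\le\frac1j,\qquad h_j\le e^{-1/\eps_j}.
\end{equation}
Let $\tilde g_j$ be the metric of Proposition~\ref{prop:block}, and define
\[
g=g_0+\sum_{j\ge1}(\tilde g_j-g_0).
\]

By \eqref{eq:small} and \eqref{eq:choice}, the series converges on compact sets together with all its derivatives. The summands have disjoint supports, so property 4 gives $\frac12g_0\le g\le2g_0$. Hence $g$ is a complete smooth metric.

Differentiating term by term shows that $g$ has the same jet as $\tilde g_j$ at every point not lying over some $D_i$ with $i\ne j$. It has the same jet as $g_0$ at every point lying over none of the discs. In particular, $g$ has $\sec\ge0$.

\section{Verifications}\label{sec:ver}

\subsection{Three Test Curves}

Consider one block, and let $1\le\tau\le T-1$. In the coordinates $(x,y,t)$, define
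\begin{align*}
A_\tau(s)&=(0,\,s,\,\tau), & -\tfrac32&\le s\le\tfrac32,\\
B_\tau(s)&=(s,\,0,\,\tau), & -\tfrac32&\le s\le0,\\
Z_\tau(s)&=(s,\,0,\,\tau-\eps\ell(s)), & 0&\le s\le\tfrac32.
\end{align*}
Since $|\eps\ell|\le C\lambda\le\frac12$, the curves lie in $\{0<t<T\}$. There $\rho=1$ and $\tilde g=g'$. For block $j$, the curves lie over $\Gamma_j^+\cup\Gamma_j^-$, so $g$ and $\tilde g_j$ have the same jets along them.

\begin{lemma}[Approximate geodesics]\label{lem:curves}
Each of these curves $\gamma$ satisfies
\[
\nabla_{\gamma'}\gamma'=\beta\gamma'+e,\qquad |\beta|\le1,\qquad |e|\le C\sigma,
\]
with $\beta=0$ for $A_\tau$ and $B_\tau$.
\end{lemma}

\begin{proof}
We use the Christoffel symbols \eqref{eq:chr}. Outside $Q$ the curves are geodesics of the product metric, so we may work over $Q$.

The acceleration of $A_\tau$ has components $(-bb_x/a^2,\ b_y/b,\ -bb_t)$. On $x=0$ we have $V=\sigma\zeta$ and $V_x=\sigma\zeta_x$, so each component is $O(\sigma)$.

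For a curve $(s,0,t(s))$, evenness in $y$ gives $a_y=0$. The acceleration is therefore
\[
\beta_0\,\partial_x+(t''-aa_t)\,\partial_t,\qquad \beta_0=\frac{a_x+2a_tt'}{a},
\]
where, on $y=0$,
\[
a=1-\sigma e^{-t}\zeta+t\eps w,\qquad a_t=\sigma e^{-t}\zeta+\eps w.
\]
Along $B_\tau$ we have $w=0$ and $t'=0$, so the acceleration is $O(\sigma)$.

Along $Z_\tau$ we have $t'=O(\lambda)$, $t''=\eps w$ and $\beta_0=O(\lambda)$. Moreover,
\[
t''-aa_t=(1-a)\eps w-a\sigma e^{-t}\zeta=O(\lambda^2+\sigma).
\]
Take $\beta=\beta_0$ and $e=(t''-aa_t-\beta_0t')\,\partial_t$. Since $\lambda^2\le\sigma$, the claim follows.
\end{proof}

\subsection{Rigidity of Smooth Convex Functions}

Define the band $E$ and the compact set $X$ by
\[
E=\{q\in\Sigma:|\langle q,p_\infty\rangle|\le\tfrac12\},\qquad X=E\cup\Gamma_\infty^+\cup\Gamma_\infty^-.
\]
The set $X$ misses all the discs $D_j$. It is a union of great circles, each of which meets the great circle $p_\infty^\perp\cap\Sigma\subset E$. For $t>0$, each of these circles is a closed geodesic of $g$ at height $t$. The vertical lines over $X$ are also geodesics.

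Consequently, if $f$ is convex near $X\times I$, where $I\subset(0,\infty)$ is an interval, then
\begin{equation}\label{eq:Phi}
f(q,t)=\Phi(t)\qquad\text{for }q\in X,\ t\in I,
\end{equation}
for some convex function $\Phi$. This holds without any smoothness assumption on $f$.

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $\tau\ge1$. If $f$ is convex and of class $C^{2,\alpha}$ near $X\times\{\tau\}$, then $\Phi'(\tau)\le0$.
\end{proposition}

\begin{proof}
Fix a compact neighborhood of $X\times\{\tau\}$ in the domain of $f$. Let $L$ bound $|df|$ on it. Let $H$ bound the $\alpha$-H\"older constants of the second derivatives of $f$ along unit-speed horizontal great-circle arcs in it.

Take $j$ large, and suppress the index $j$. Put $\tau'=\tau+\frac12\eps h^2$. Then $\tau'\le T-1$, and the curves $A_\tau$, $B_\tau$, $Z_{\tau'}$ lie in the chosen neighborhood. Their portions with $1.4\le|s|\le1.5$ are horizontal and lie over $E$, so $f$ is constant on those portions.

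For each of the three curves $\gamma$, Lemma~\ref{lem:curves} and convexity give
\begin{equation}\label{eq:ode}
(f\circ\gamma)''=\Hess f(\gamma',\gamma')+df(\nabla_{\gamma'}\gamma')\ge\beta\,(f\circ\gamma)'-C\sigma L.
\end{equation}
Write $G(s)=f(s,0,\tau)$.

\emph{The first curve.} Both endpoint values of $f\circ A_\tau$ equal $\Phi(\tau)$. Since $\beta=0$, inequality \eqref{eq:ode} gives
\[
G(0)=f(A_\tau(0))\le\Phi(\tau)+C\sigma L.
\]

\emph{The second curve.} On $[-\frac32,0]$ we have $G''\ge-C\sigma L$. Also $G(-\frac32)=\Phi(\tau)$ and $G'(-\frac32)=0$. Integration bounds $G$ from below, and the two endpoint values bound it from above. Thus
\begin{equation}\label{eq:left}
|G(s)-\Phi(\tau)|\le C\sigma L\qquad(-\tfrac32\le s\le0).
\end{equation}

\emph{The third curve.} At $s=\frac32$, the function $f\circ Z_{\tau'}$ has value $\Phi(\tau')$ and derivative zero. Multiply \eqref{eq:ode} by $\exp(-\int_0^s\beta)$ and integrate from $s$ to $\frac32$. This gives $(f\circ Z_{\tau'})'\le C\sigma L$, and hence $f\circ Z_{\tau'}\ge\Phi(\tau')-C\sigma L$. Since $\ell(h)=h^2/2$, we have $Z_{\tau'}(h)=(h,0,\tau)$. By convexity of $\Phi$,
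\begin{equation}\label{eq:right}
G(h)\ge\Phi(\tau')-C\sigma L\ge\Phi(\tau)+\tfrac12\eps h^2\Phi'(\tau)-C\sigma L.
\end{equation}

Now consider the third difference
\[
J=G(h)-3G(0)+3G(-h)-G(-2h).
\]
By \eqref{eq:left} and \eqref{eq:right}, $J\ge\frac12\eps h^2\Phi'(\tau)-C\sigma L$. On the other hand, $J$ is the difference of two second differences. So $J=h^2(G''(s_1)-G''(s_2))$ for some $s_1,s_2\in[-2h,h]$, and $J\le3Hh^{2+\alpha}$. Recalling that $\sigma=N\eps^2h^2$, we obtain
\begin{equation}\label{eq:key}
\Phi'(\tau)\le CN\eps L+\frac{6Hh^\alpha}{\eps}.
\end{equation}
Here $C$ depends only on the fixed data of block $j$, and $L,H$ do not depend on $j$. By \eqref{eq:choice}, the right side is at most $L/j+6H\eps_j^{-1}e^{-\alpha/\eps_j}$, which tends to zero as $j\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Convex functions.}
Let $f$ be convex and $C^{2,\alpha}$ on $\R^3$. By Proposition~\ref{prop:rigid}, $\Phi$ is nonincreasing on $[1,\infty)$. For $q\in E$, the radial lines over $q$ and $-q$ form a single geodesic through the origin. Along it, $f$ is convex and has the same value at the two points of each height $t>0$. Hence $\Phi$ is also nondecreasing.

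It follows that $f$ is constant on $E\times[1,\infty)$. This set has interior points, so the constant is the global minimum of $f$.

Fix $q\in E$, and let $\varrho_n$ be the distance to $(q,n)$, for integers $n\ge1$. Along any geodesic starting at this minimum point, $f$ is nondecreasing. Therefore $\langle\nabla f,\nabla\varrho_n\rangle\ge0$ almost everywhere. Since $g\le2g_0$, the sphere $\Sigma\times\{n\}$ has diameter less than $5$. The function
\[
\xi_n=\begin{cases}\max(\varrho_n-5,\,0),&t\le n,\\ 0,&t>n,\end{cases}
\]
is thus Lipschitz with compact support, and
\[
0\le\int\xi_n\,\Delta f=-\int\langle\nabla\xi_n,\nabla f\rangle\le0.
\]
At any given point, $\xi_n>0$ for all large $n$. Hence $\Delta f=0$ everywhere. As $\Hess f\ge0$, we get $\Hess f=0$. So $\nabla f$ is parallel and has a zero, and $f$ is constant.

\paragraph{Convex domains.}
Suppose that a smooth convex domain $D$ contains $\{t\le2\}$. By (CG2), the function $f=-\dist(\cdot,\partial D)$ is convex in the interior of $D$. It is smooth at all interior points sufficiently close to $\partial D$.

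Let $\tau_0>1$ be the first height above $1$ at which $X\times\{\tau_0\}$ meets $\partial D$. For $1\le t<\tau_0$, formula \eqref{eq:Phi} holds with $\Phi(t)<0$, and $\Phi(t)\to0$ as $t\uparrow\tau_0$. For $t$ close to $\tau_0$, all of $X\times\{t\}$ therefore lies in the region where $f$ is smooth. Proposition~\ref{prop:rigid} shows that $\Phi$ is nonincreasing for these $t$. A negative nonincreasing function cannot tend to zero, which is a contradiction.

\paragraph{Approximation.}
Let $F$ be a convex exhaustion and fix $q\in X$. Choose $\tau>1$ with $F(q,\tau)>F(q,1)$. By Proposition~\ref{prop:rigid}, every $C^{2,\alpha}$ convex function $f$ defined near $X\times[1,\tau]$ satisfies $f(q,\tau)\le f(q,1)$. Hence $F$ is not a uniform limit of such functions on $X\times[1,\tau]$. \qed

\subsection{Other Dimensions}

\begin{theorem}[The dimension threshold]\label{thm:dim}
Let $n\ge2$. Every complete noncompact $n$-manifold with $\sec\ge0$ has a $C^\infty$ convex exhaustion if and only if $n=2$.
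\end{theorem}

\begin{proof}
For $n\ge3$, take the product of $(\R^3,g)$ with Euclidean $\R^{n-3}$. A smooth convex exhaustion would restrict to one on the totally geodesic slice $\R^3\times\{0\}$, contrary to Theorem~\ref{thm:main}. The case $n=2$ follows from standard results and is proved in Appendix~\ref{app:surf}. We claim no novelty for that case.
\end{proof}

\section{Discussion}

We have shown that the positivity hypothesis in the exhaustion theorem of Greene and Wu cannot be weakened to nonnegativity in dimension three. The same manifold rules out smoothing the sublevel sets and smoothing on compact sets. By (CG1), it nevertheless has a continuous convex exhaustion.

The construction depends on a difference between the metric and its convex functions. Below height $T$, the metric involves the short scale $h$ only through the tilt $\ell$, whose derivatives are all $O(h)$. Convex functions, on the other hand, are forced to bend within distance $h$ of the center of the block. The derivatives of the metric detect this scale only above height $T$, which we send to infinity.

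The main limitation concerns regularity. The forced variation of the second derivative is of order $\eps_j$, which tends to zero. Our argument therefore does not exclude convex exhaustions of class $C^1$ or $C^2$, and we do not know whether they always exist in dimension three. It does apply with any prescribed modulus of continuity $\omega$ in place of a H\"older modulus: one only has to choose $h_j$ so that $\omega(3h_j)/\eps_j\to0$. The use of infinitely many compactly supported patches also means that the method says nothing about real analytic metrics.

\appendix
\section{Additional Derivations}

\subsection{Connection and Curvature of a Diagonal Metric}\label{app:diag}

Up to symmetry in the lower indices, the Christoffel symbols of \eqref{eq:diag} that can be nonzero are
\begin{equation}\label{eq:chr}
\begin{aligned}
&\Gamma^t_{xx}=-aa_t, &&\Gamma^x_{xx}=a_x/a, &&\Gamma^y_{xx}=-aa_y/b^2, &&\Gamma^x_{xy}=a_y/a, &&\Gamma^x_{xt}=a_t/a,\\
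&\Gamma^t_{yy}=-bb_t, &&\Gamma^y_{yy}=b_y/b, &&\Gamma^x_{yy}=-bb_x/a^2, &&\Gamma^y_{xy}=b_x/b, &&\Gamma^y_{yt}=b_t/b.
\end{aligned}
\end{equation}
In the orthonormal coframe $\omega^0=dt$, $\omega^1=a\,dx$, $\omega^2=b\,dy$, the connection forms are
\[
\omega^1_0=a_t\,dx,\qquad \omega^2_0=b_t\,dy,\qquad \omega^1_2=\frac{a_y}b\,dx-\frac{b_x}a\,dy.
\]
The structure equations give
\begin{align*}
\Omega^1_0&=a_{tt}\,dt\wedge dx-(a_{ty}-a_yb_t/b)\,dx\wedge dy,\\
\Omega^2_0&=b_{tt}\,dt\wedge dy+(b_{tx}-b_xa_t/a)\,dx\wedge dy,
\end{align*}
and the coefficient of $dx\wedge dy$ in $\Omega^1_2$ is $abk$. For a suitable choice of signs of the basis bivectors, the curvature operator therefore has the quadratic form
\[
kz_0^2+k_1z_1^2+k_2z_2^2+2c_1z_0z_1+2c_2z_0z_2.
\]
Under the hypotheses of Lemma~\ref{lem:crit}, $|2c_iz_0z_i|\le\frac14z_0^2+k_iz_i^2$ for $i=1,2$. The form is then nonnegative, which proves the lemma.

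\subsection{Proof of Lemma~\ref{lem:curv}}\label{app:curv}

On $\Sigma\times[-2,-1]$ the metric $g_0$ has positive curvature. By \eqref{eq:small}, so does $\hat g$ when $\delta$ is small. It remains to check the metric \eqref{eq:ab} on $Q\times[-1,T+2]$.

For $g_0$ we have $k=(1-\phi'^2)/\rho^2>0.99$. For small $\delta$ we may therefore assume that
\[
k\ge\tfrac12,\qquad 0.9\le a,b\le1.1,\qquad |a_y|\le1.
\]
Since the term $tW$ is linear in $t$,
\begin{equation}\label{eq:k12}
k_1=\frac{\phi''\cos y+e^{-t}U}{a}\ge\tfrac12\phi''+cU,\qquad
k_2=\frac{\phi''+e^{-t}V}{b}\ge cV.
\end{equation}

We use the following bounds:
\[
|U_y|\le C\sqrt{\delta U},\qquad |V_x|\le C\sqrt{\delta V},\qquad
V|y|\le C\sqrt{\delta U},\qquad |W_y|\le C\sqrt{U/N}.
\]
The first two are Glaeser's inequality, since $U,V\ge0$ have $C^2$ norm $O(\delta)$. The third follows from $V\le2\delta\zeta$ and $U\ge\delta\zeta y^2$. For the fourth, $|W_y|\le C\lambda$, and $U\ge N\lambda^2$ on the support of $W$.

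From \eqref{eq:ab},
\[
a_{ty}=\phi'\sin y+e^{-t}U_y+W_y,\qquad
a_y=-\rho\sin y-e^{-t}U_y+tW_y,\qquad
b_t=-\phi'+e^{-t}V.
\]
Substituting in \eqref{eq:c} and using the bounds above gives
\[
|c_1|\le3|\phi'|+C\bigl(\sqrt\delta+N^{-1/2}\bigr)\sqrt U.
\]
By \eqref{eq:phi} and \eqref{eq:k12}, for small $\delta$ and large $N$,
\[
c_1^2\le18\cdot10^{-4}\phi''+C(\delta+N^{-1})U\le k_1/4.
\]
Finally, $b_{tx}=e^{-t}V_x=-b_x$ and $a_t$ is bounded. Hence $c_2^2\le C\delta V\le k_2/4$ for small $\delta$. Lemma~\ref{lem:crit} now applies. \qed

\subsection{Proof of Lemma~\ref{lem:hess}}\label{app:hess}

On $\Sigma\times[T,T+2]$ we have $\rho=1$ and $\hat g=g'$. Near any point lying over the complement of $Q'$, both $\psi$ and $W$ vanish. There
\[
\Hess u=\Hess t=e^{-t}\bigl(aU\,dx^2+bV\,dy^2\bigr)\ge0,
\]
where the expression is understood to be zero outside $Q$.

Over $Q'$ we have $U=\delta y^2+\sigma$ and $V=\delta x^2+\sigma$. Since $m$ is even, $|m'(y)|\le C|y|$. Consequently
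\[
a-1=O(y^2+\lambda),\qquad a_x=O(\lambda),\qquad a_y=O(|y|),\qquad b_x=O(|x|),\qquad b_y=0.
\]
The definition of $\eta$ gives $|\eta|\le C\min(x^2,h)$ and $|\eta'|\le C\min(|x|,h)$. Thus
\begin{gather*}
|d\psi|\le C\lambda,\qquad |\psi_x|\le C\eps|x|,\qquad |\psi_y|\le C\eps x^2|y|,\\
|\psi_{xy}|\le C\eps|xy|,\qquad |\psi_{yy}|\le C\eps x^2.
\end{gather*}
The remaining second derivative has a sign once $W$ is added to it:
\begin{equation}\label{eq:cancel}
\psi_{xx}+W=\eps m\,(\eta''+w)\ge0.
\end{equation}
Indeed, for $x\le r$ we have $w=0$ and $\eta''\ge0$. For $x\ge r$ we have $\eta''=\ell''=-w$.

Let $S_{ij}$ denote the coordinate components of $\Hess u$. By \eqref{eq:chr},
\begin{align*}
S_{xx}&=aa_t+\psi_{xx}-\frac{a_x}a\psi_x+\frac{aa_y}{b^2}\psi_y, &
S_{yy}&=bb_t+\psi_{yy}+\frac{bb_x}{a^2}\psi_x,\\
S_{xy}&=\psi_{xy}-\frac{a_y}a\psi_x-\frac{b_x}b\psi_y, &
S_{tt}&=0,\\
S_{xt}&=-\frac{a_t}a\psi_x, &
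S_{yt}&=-\frac{b_t}b\psi_y.
\end{align*}
Write $aa_t=ae^{-t}U+W+(a-1)W$, and note that $(a-1)W=O(\eps y^2+\lambda^2)$. With \eqref{eq:cancel}, the preceding bounds give
\begin{gather*}
S_{xx}\ge cU-C(\eps y^2+\lambda^2),\qquad S_{yy}\ge cV-C\eps x^2,\\
|S_{xy}|\le C\eps|xy|,\qquad |S_{xt}|+|S_{yt}|\le C\lambda.
\end{gather*}

For a vector $z=z_0\partial_t+z_1\partial_x+z_2\partial_y$, we also have
\begin{align*}
du(z)^2&\ge\tfrac12z_0^2-C\lambda^2(z_1^2+z_2^2),\\
2|S_{xy}z_1z_2|&\le C\eps(y^2z_1^2+x^2z_2^2),\\
2|S_{xt}z_0z_1|+2|S_{yt}z_0z_2|&\le\tfrac12z_0^2+C\lambda^2(z_1^2+z_2^2).
\end{align*}
Combining these estimates and substituting $\sigma=N\lambda^2$ yields
\[
(\Hess u+du^2)(z,z)\ge(c\delta-C\eps)(y^2z_1^2+x^2z_2^2)+(cN-C)\lambda^2(z_1^2+z_2^2).
\]
The right side is nonnegative when $\eps/\delta$ is small and $N$ is large. \qed

\section{Smooth Convex Exhaustions on Surfaces}\label{app:surf}

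Let $M$ be a complete noncompact surface of nonnegative curvature. We use three published facts.
\begin{itemize}
\item Either $M$ is a flat cylinder or M\"obius band, or it is a plane with total curvature at most $2\pi$ \cite{CV}.
\item A compact oriented manifold with $\sec\ge0$ and smooth strictly convex boundary has a smooth strictly convex function \cite[Section 2]{PSUZ}.
\item A strictly convex function can be uniformly approximated by smooth strictly convex functions \cite{GW76,GW79}.
\end{itemize}
For a flat cylinder or M\"obius band, the squared distance to the central circle is a smooth convex exhaustion. Assume now that $M$ is a plane, and let $F$ be a convex exhaustion.

For each large integer $i$, the set $\{F\le i+3\}$ is a convex disc. Join sufficiently close consecutive points of its boundary by short geodesics. This gives a simple geodesic polygon $P_i$ that encloses $\{F\le i+2\}$ and has all interior angles at most $\pi$.

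Suppose first that some $P_i$ has all angles equal to $\pi$. Then it is a closed geodesic, and by Gauss--Bonnet it encloses total curvature $2\pi$. Its exterior is therefore flat, and so is a product half-cylinder. Take a smooth convex function of the height in this half-cylinder that vanishes near height zero and tends to infinity. Extended by zero, it is a smooth convex exhaustion.

Otherwise each $P_i$ has an angle less than $\pi$. Discard the vertices with angle $\pi$. Along a slight extension of each remaining side, take Fermi coordinates $(s,n)$, with $n$ pointing inward, and replace the side by the curve $n=\theta e^s$. If $K\ge0$ denotes the Gauss curvature, the new curve has inward geodesic curvature
\[
\theta(1+K)e^s+O(\theta^2),
\]
which is positive for small $\theta>0$. Near the old vertices, consecutive curves still meet at angles less than $\pi$. Rounding these corners gives a disc that contains $\{F\le i+2\}$ and has smooth strictly convex boundary. By the second fact, this disc has a smooth strictly convex function $v_i$, which we may take to be positive.

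For a sufficiently large constant $R_i$, define
\[
F_i=\begin{cases}\max\{v_i,\ R_i(F-i-1)\},&F\le i+2,\\ R_i(F-i-1),&F>i+2.\end{cases}
\]
This is a positive convex function on $M$ that equals $v_i$ on $\{F\le i\}$. Choose $\theta_i>0$ so that $\sum_i\theta_iF_i$ converges locally uniformly. Then $F+\sum_i\theta_iF_i$ is a strictly convex exhaustion, and the third fact gives a smooth one. \qed

\end{document}
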